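\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\di}{\mathrm{d}}
\newcommand{\cone}{\mathcal{C}^+}
\newcommand{\EMS}{\mathrm{T}}
\newcommand{\KS}{\widetilde{\Sigma}}
\newcommand{\eps}{\epsilon}

\title[Sharp Kerr--Vlasov estimates]{Sharp energy and Morawetz estimates for the massless Vlasov equation on subextremal and extremal Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $|a|\leq M$, the largest factor by which the energy of a massless Vlasov field outside a Kerr black hole can grow in time $t$ is comparable to $\min\{1+t/M,(1-a^2/M^2)^{-1/2}\}$. The energy is therefore uniformly bounded if and only if $|a|<M$. We prove Morawetz estimates in the whole range, with the optimal degeneracy at trapping and the optimal dependence on $a$. For compactly supported data, the stress-energy tensor decays exponentially if $|a|<M$, and it can grow linearly along the horizon if $|a|=M$. As a corollary, uniform energy boundedness fails for the wave equation on extremal Kerr.
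\end{abstract}

\maketitle

\section{Introduction}

This paper decides, for every value of the rotation parameter, whether the energy of a massless Vlasov field outside a Kerr black hole is uniformly bounded, and it establishes sharp Morawetz estimates in the same range. Energy and Morawetz estimates for very slow rotation are due to Andersson, Blue, and Joudioux \cite{ABJ}.

After a rescaling and a reflection in $\phi$, we may take $M=1$ and $0\leq a\leq 1$. Put
\[
\eps=\sqrt{1-a^2},\quad r_+=1+\eps,\quad \Delta=r^2-2r+a^2,\quad A=r^2+a^2,\quad \rho^2=r^2+a^2\cos^2\theta .
\]
The surface gravity is $\eps/(2r_+)$, and we read $1/\eps=\infty$ in the extremal case $a=1$. In the exterior $r>r_+$, the metric is
\[
g=-\frac{\Delta}{\rho^2}(\di t-a\sin^2\theta\,\di\phi)^2+\frac{\sin^2\theta}{\rho^2}(A\,\di\phi-a\,\di t)^2+\frac{\rho^2}{\Delta}\di r^2+\rho^2\di\theta^2 .
\]
We use the Boyer--Lindquist slices $\Sigma_t$, and also the level sets $\KS_\tau\subset\{r\geq r_+\}$ of the Kerr--Schild time $\tau=t+\int 2r\Delta^{-1}\di r$, which cross the future horizon. With them go the vector fields
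\[
T=\partial_t+\frac{a}{A}\partial_\phi,\qquad N=-\nabla\tau .
\]
Both are timelike in the exterior. On the horizon, $T$ is null and $N$ is timelike.

Let $\cone$ be the bundle of future-directed null vectors, and let $\di v$ be the invariant measure on a fibre $\cone_x$. A solution of the massless Vlasov equation is a function $f:\cone\to[0,\infty)$ which is invariant under the geodesic flow. It is smooth unless we say otherwise, and in statements involving $\tau$ it need only be defined over $\{\tau\geq0,\ r\geq r_+\}$. The degenerate and non-degenerate energies are
\[
E_T[f](t)=\int_{\Sigma_t}\EMS[f](T,n),\qquad E_N[f](\tau)=\int_{\KS_\tau}\EMS[f](N,n),\qquad \EMS_{\alpha\beta}[f]=\int_{\cone_x}f v_\alpha v_\beta\,\di v,
\]
where $n$ is the future unit normal. A single particle has the constants of motion
\[
e=-v_t,\qquad l=v_\phi,\qquad K=v_\theta^2+\frac{(l-ae\sin^2\theta)^2}{\sin^2\theta},
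\]
the last being Carter's \cite{Carter}, and the energies $h_T=-g(T,v)$ and $h_N=-g(N,v)$. We also set
\[
E_+[f]=E_T\big[(1+|e|/h_T)f\big],\qquad G(t)=\min\{1+t,\,1/\eps\}.
\]
The constants in $\lesssim$ and $\simeq$ are universal, and in particular independent of $a$, unless a dependence is indicated.

\begin{theorem}[Sharp energy bound]\label{thm:energy}
For all $a\in[0,1]$, $X\in\{T,N\}$, and $t\geq0$,
\begin{equation}\label{eq:energy}
\sup_f\frac{E_X[f](t)}{E_X[f](0)}\simeq G(t),
\end{equation}
where $f$ ranges over solutions with $0<E_X[f](0)<\infty$. Thus $E_X$ is uniformly bounded if and only if $a<1$. If $a=1$, there is a solution for which $E_X[f]$ is initially finite but is unbounded in time. On the other hand, $E_+[f](t)\simeq E_+[f](0)$ for all $a\in[0,1]$ and $t\in\mathbb{R}$.
\end{theorem}

To state the Morawetz estimate, let $\di r_*=A\Delta^{-1}\di r$ and $P=Ae-al=Ah_T$, and define
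\begin{gather*}
\mu=\frac{\Delta v_r}{P},\qquad
\nu=\frac1A\Big(\frac{2r\Delta e}{P}-(r-1)\Big),\qquad
\Lambda=\frac1A\Big(\frac{(r-1)^3+\eps^2}{r}\Big)^{1/2},\\
D=\min\big\{1,\max(|\mu|,|\nu|/\Lambda)\big\}.
\end{gather*}
Here $\mu\in[-1,1]$ is the radial direction cosine of the particle, and $\nu$ governs its radial acceleration; for $a=0$ one has $\nu=(r-3)/r^2$. The function $D$ vanishes exactly on the null geodesics of constant $r$, and it serves as a distance to them in phase space. Their Lyapunov exponent is comparable to $\Lambda$.

\begin{theorem}[Sharp Morawetz estimate]\label{thm:morawetz}
Let $w(r)\geq0$ be continuous with $\int w\,\di r_*\leq1$, and let $\omega:[0,1]\to[0,1]$ be continuous and non-decreasing with $\omega(\frac12)>0$. Put
\[
W=w|\mu|+(1-\mu^2)\big(|\nu|+\Lambda\,\omega(D)\big),\qquad I_\omega=\int_0^1\frac{\omega(\delta)}{\delta}\,\di\delta .
\]
Suppose that $I_\omega<\infty$. Then, for all $a\in[0,1]$,
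\begin{equation}\label{eq:morT}
\int_{-\infty}^\infty E_T[Wf](t)\,\di t\lesssim_\omega\min\big\{E_+[f](0),\ \eps^{-1}E_T[f](0)\big\},
\end{equation}
and, for all $a\in[0,1)$ and $\eta>0$,
\begin{equation}\label{eq:morN}
\int_0^\infty E_N[r^{-1-\eta}\omega(D)f](\tau)\,\di\tau\lesssim_{\omega,\eta}\eps^{-2}E_N[f](0).
\end{equation}
The factors $\eps^{-1}$ and $\eps^{-2}$ are optimal as $a\to1$, and no finite constant can replace them when $a=1$. If $I_\omega=\infty$, then both estimates are false for every $a$, whatever the constant.
\end{theorem}

For example, $\omega(\delta)=(1-\log\delta)^{-k}$ is allowed exactly when $k>1$. The contrast between $a<1$ and $a=1$ is also visible pointwise, for bounded data.

\begin{theorem}[Pointwise decay and growth]\label{thm:pointwise}
Let $f$ have bounded, continuous data on $\KS_0$, supported in $\{r\leq R,\ h_N\leq R\}$.
\begin{enumerate}
\item If $a<1$, then, with a universal constant $c>0$,
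\[
\EMS[f](N,N)\lesssim_{a,R}\|f\|_{L^\infty}\exp(-c\eps\tau)\qquad\text{for }\tau\geq0,\ r_+\leq r\leq R .
\]
\item Let $a=1$. Suppose that the data have compact support in the part of $\cone$ over $\{r>1\}$, and that they are positive at some point where $l=2e$, $K<4e^2$, and $v^r<0$. Then, for all large $\tau$ and with constants depending on $f$,
\[
\frac1\tau\int_0^\tau\!\!\int_{S^2}\EMS[f](N,N)\big|_{r=1}\simeq\tau,
\qquad
E_N[\mathbf{1}_{\{r\leq1+C/\tau\}}f](\tau)\gtrsim1 .
\]
\end{enumerate}
\end{theorem}

Points as in the second part exist at every radius, for example in the equatorial plane with $K=e^2$. The growth rate there is determined for time averages; we do not prove a matching upper bound at each point of the horizon.

\begin{corollary}[The wave equation]\label{cor:wave}
Define $E_T[\psi]$ and $E_N[\psi]$ as above, using the stress-energy tensor of a scalar field. For all $a\in[0,1]$, $X\in\{T,N\}$, and $t\geq0$, there is a smooth finite-energy solution of $\Box_g\psi=0$ with $E_X[\psi](t)\gtrsim G(t)E_X[\psi](0)>0$. In particular, neither energy is uniformly bounded by its initial value on extremal Kerr.
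\end{corollary}

The proof in \cite{ABJ} adapts the symmetry-strengthened vector fields of \cite{AB}. It needs $a\ll1$, it uses an energy of order six in $v$, and its bulk term vanishes quadratically on the trapped set. Remark \ref{rem:ABJ} compares the statements. Later work on massless Vlasov fields has treated spherically symmetric black holes. On Schwarzschild, Bigorgne \cite{Big} proved integrated and superpolynomial decay, and Bigorgne and Velozo Ruiz \cite{BV} obtained integrated estimates without relative degeneration for norms that include derivatives of $f$. On Reissner--Nordstr\"om, Weissenbacher \cite{Wei} proved exponential decay in the subextremal case and sharp decay like $\tau^{-2}$ in the extremal case. Theorem \ref{thm:pointwise} extends the first of these results to Kerr, and it shows that the second has no analogue on the extremal Kerr horizon.

For the wave equation, boundedness and integrated decay for $a<1$ were proved by Dafermos, Rodnianski, and Shlapentokh-Rothman \cite{DRS}; see \cite{HK} for a recent physical-space proof when $a\leq0.75$. For a fixed $a<1$, the mere boundedness of the Vlasov energy could also be extracted from \cite{DRS} with the Gaussian beams of Sbierski \cite{Sb}, but this would not give the size of the constant. Weights which degenerate only logarithmically at trapping were used for waves on Schwarzschild in \cite{MMTT}.

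On extremal Kerr, boundedness is known for axisymmetric waves \cite{Ar}. Without symmetry, Fang, Giorgi, and Wan \cite{FGW} proved it on slowly rotating extremal Kerr--Newman black holes. Corollary \ref{cor:wave} rules out a bound without loss on extremal Kerr, though it leaves room for one that loses derivatives. Theorem \ref{thm:pointwise}(2) is a kinetic counterpart of the azimuthal instability of Casals, Gralla, and Zimmerman \cite{CGZ} and Gajic \cite{Gajic}, in which first transversal derivatives of a wave grow like $\tau^{1/2}$ and the energy concentrates at the horizon.

We estimate one geodesic at a time, instead of constructing multipliers. Two Riccati equations drive the argument. The first, \eqref{eq:Y}, is a form of the red-shift effect \cite{DR}. The second, \eqref{eq:xi}, expresses the known instability of trapping in Kerr \cite{DRS,Dy} in a way that remains uniform as trapped orbits approach an extremal horizon. The lower bounds come from geodesics at the superradiant threshold, which are the massless versions of the critical particles of Ba\~nados, Silk, and West \cite{BSW}.

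Section \ref{sec:prel} collects the geodesic equations and reduces estimates for $f$ to estimates for particles. Section \ref{sec:main} proves Theorems \ref{thm:energy} and \ref{thm:morawetz} and Corollary \ref{cor:wave}. Section \ref{sec:pointwise} proves Theorem \ref{thm:pointwise}.

\section{Preliminaries}\label{sec:prel}

Throughout, we write
\[
y=r-1,\qquad z=r-r_+,\qquad \beta=A\Lambda,\qquad \xi=\nu/\Lambda .
\]
Then
\begin{equation}\label{eq:basic}
\Delta=y^2-\eps^2=z(z+2\eps),\qquad \beta^2=\frac{y^3+\eps^2}{r}=y^2-\frac{\Delta}{r},\qquad \Lambda\gtrsim\frac{\eps}{r}.
\end{equation}

\subsection{The Kerr geometry}
Let $b=l-ae\sin^2\theta$, so that $P=\rho^2e-ab$ and $|b|\leq\sqrt K\sin\theta$. In the exterior $P>0$, because $T$ is timelike. Define
\[
Y=v_r+\frac P\Delta=\frac{(1+\mu)P}{\Delta}\geq0 .
\]
This is the radial momentum in ingoing Kerr coordinates, and it is regular at the future horizon. The inverse metric is given by
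\begin{equation}\label{eq:ham}
\rho^2g^{-1}(v,v)=\Delta v_r^2-\frac{P^2}{\Delta}+K=\Delta Y^2-2PY+K .
\end{equation}
Therefore, on $\cone$,
\begin{equation}\label{eq:null}
K=\frac{(1-\mu^2)P^2}{\Delta}=(1-\mu)PY .
\end{equation}
Since $r^2|e|\leq P+\sqrt K$, $|l|\leq\sqrt K+|e|$, and $\sqrt\Delta\leq r$, it follows that
\begin{equation}\label{eq:el}
|e|\leq\frac{2P}{r\sqrt\Delta},\qquad |l|\leq\frac{3P}{\sqrt\Delta}.
\end{equation}

Let $\lambda$ be the parameter of the Hamiltonian flow of one half of \eqref{eq:ham}, and denote $\di/\di\lambda$ by a dot. Thus $\dot x^\alpha=\rho^2v^\alpha$. Hamilton's equations give
\begin{gather}
\dot r=\mu P,\qquad \dot t=\frac{AP}{\Delta}+ab,\qquad \dot\tau=\rho^2h_N=P+2rY+ab,\label{eq:flow}\\
\dot Y=Y(2re-yY).\label{eq:Y}
\end{gather}
By \eqref{eq:null}, $|ab|\leq\sqrt K\leq\frac12(P+2Y)$. Also, $Y\lesssim h_T$ for $r\geq8$. Hence
\begin{equation}\label{eq:hN}
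\dot\tau\simeq P+rY,\qquad \dot\tau\geq rY,\qquad h_N\simeq h_T+Y,\qquad |e|\lesssim h_N .
\end{equation}

It is convenient to use a second parameter $s$, defined by $\di s=AP\Delta^{-1}\di\lambda$. We have $|ab|\Delta/(AP)\leq a\sqrt\Delta/A\leq\frac12$, so
\begin{equation}\label{eq:times}
\tfrac12\,\di s\leq\di t\leq\tfrac32\,\di s,\qquad \di\tau\simeq\frac{\Delta+r(1+\mu)}{A}\,\di s\lesssim\di s .
\end{equation}
Differentiating $1+\mu=\Delta Y/P$ with the help of \eqref{eq:flow} and \eqref{eq:Y} gives the radial equations
\begin{equation}\label{eq:radial}
\frac{\di r_*}{\di s}=\mu,\qquad\frac{\di\mu}{\di s}=(1-\mu^2)\nu .
\end{equation}

\subsection{The stress-energy tensor and the particle flux}
Given a solution $f$, consider the measure $m_f=f\,|g(n,v)|\,\di v\,\di\mathrm{vol}$ on the part of $\cone$ over the initial slice. We regard it as a measure on null geodesics. By Liouville's theorem, the geodesic flow carries $m_f$ to the corresponding flux measure on any other hypersurface transverse to the geodesics; see \cite{Lind}. Each $\Sigma_t$ is a Cauchy surface for the exterior, and each null geodesic in $\{\tau\geq0,\ r\geq r_+\}$ comes from $\KS_0$. Thus, for $X\in\{T,N\}$ and any function $F\geq0$ on $\cone$,
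\begin{equation}\label{eq:liouville}
E_X[Ff](t)=\int (Fh_X)(\gamma(t))\,\di m_f(\gamma).
\end{equation}
Here $\gamma$ is parametrised by the time function that goes with $X$, and the integrand is zero once $\gamma$ has entered the black hole. Geodesics starting on the horizon form a null set.

By \eqref{eq:liouville}, an inequality valid along every null geodesic gives the same inequality for every $f$. Conversely, one can choose smooth, compactly supported data for which $m_f$ converges to a point mass at a given $\gamma$. For continuous $F$, the right side of \eqref{eq:liouville} then converges to $(Fh_X)(\gamma(t))$, locally uniformly while $\gamma$ is in the exterior. So lower bounds also reduce to single geodesics.

\begin{lemma}\label{lem:strip}
Let $\alpha$ be a continuous, nowhere vanishing one-form on a compact subset of $\{r\geq r_+\}$, and let $R>0$. Uniformly for $x$ in this subset, the set $\{v\in\cone_x: h_N\leq R,\ |\alpha(v)|\leq\delta\}$ has measure $O(\delta)$.
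\end{lemma}

\begin{proof}
In an orthonormal frame adapted to $N$, write $v=k(1,\hat v)$ with $\hat v\in S^2$. Then $\di v=k\,\di k\,\di\hat v$ and $k\simeq h_N$. The function $\alpha(v)/k$ is affine in $\hat v$, and its vector of coefficients is bounded away from zero. A slab of width $\delta'$ meets $S^2$ in area at most $2\pi\delta'$, so the admissible $\hat v$ have area $O(\delta/k)$. Now integrate in $k$.
\end{proof}

\section{The energy and Morawetz estimates}\label{sec:main}

Label any two points of a null geodesic $\gamma$ in the exterior by $0$ and $1$. The upper bounds rest on the following four estimates, in the third of which $\tau_1\geq\tau_0$:
\begin{subequations}
\begin{align}
h_T(1)+|e|&\simeq h_T(0)+|e|,\label{eq:core1}\\
h_T(1)&\lesssim G(|t_1-t_0|)\,h_T(0),\label{eq:core2}\\
h_N(1)&\lesssim G(\tau_1-\tau_0)\,h_N(0),\label{eq:core3}\\
\int_\gamma W\,\di s&\lesssim1+I_\omega.\label{eq:core4}
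\end{align}
\end{subequations}
We prove these first. We then estimate the time spent near the horizon and construct the geodesics that show sharpness.

\subsection{The energy of a particle}
Let $Z=\{0<z\leq\eps/200\}$. This region is empty when $a=1$.

\begin{lemma}\label{lem:Z}
Let $a<1$.
\begin{enumerate}
\item The values of $h_T$ at any two points of $\gamma$ in $Z$ are comparable.
\item In $Z$, one has $\xi<-\frac12$ and $-\nu\gtrsim\eps$.
\item Where $z\geq\eps/200$, one has $|e|\lesssim h_T/\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $Z$ we have $z/\sqrt\Delta\leq1/20$ and $\sqrt\Delta\leq\eps/9$. If $r_0\leq r_1$ both lie in $Z$, then \eqref{eq:el} gives
\[
|P(r_1)-P(r_0)|=|e|(r_1^2-r_0^2)\leq2r_1z_1|e|\leq P(r_1)/5,
\]
which proves (1). By \eqref{eq:el} again, $A\nu\leq4\sqrt\Delta-y<-y/2$ in $Z$. Since $y\geq\beta$ and $y\geq\eps$, this proves (2). For $z\geq\eps/200$ we have $\Delta\gtrsim\eps^2r^2$, so (3) follows from \eqref{eq:el}.
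\end{proof}

\begin{lemma}\label{lem:energy}
Estimates \eqref{eq:core1}--\eqref{eq:core3} hold for all $a\in[0,1]$.
\end{lemma}

\begin{proof}
Recall that $h_T=e-al/A$. For $r\geq8$, \eqref{eq:el} gives $|e-h_T|\leq3h_T/\sqrt\Delta\leq h_T/2$, so $h_T+|e|\simeq|e|$. For $r\leq8$, we have $h_T+|e|\simeq|e|+a|l|$. In each of the two regions, then, $h_T+|e|$ is comparable to a constant of motion. Points in different regions are joined through a point with $r=8$. This proves \eqref{eq:core1}.

We next show that $h_T(1)\lesssim h_T(0)/\eps$ when $a<1$. If $z_0\geq\eps/200$, this follows from \eqref{eq:core1} and Lemma \ref{lem:Z}(3). If both points are in $Z$, it follows from Lemma \ref{lem:Z}(1). In the remaining case, combine these two arguments at an intermediate point with $z=\eps/200$.

For the bound in terms of time, first suppose that $|l|\leq h_T(1)/2$. Then $|h_T(1)-h_T(0)|\leq|l|$ gives $h_T(1)\leq2h_T(0)$. Otherwise, use $|\di r/\di t|\leq2\Delta/A$, $2ra\leq A$, and \eqref{eq:el} to obtain
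\[
\Big|\frac{\di h_T}{\di t}\Big|\leq\frac{2ra|l|}{A^2}\cdot\frac{2\Delta}{A}\leq\frac{2|l|\Delta}{A^2}\leq\frac{18h_T^2}{|l|}.
\]
Integrating the resulting bound on the derivative of $1/h_T$ yields
\[
\frac{h_T(1)}{h_T(0)}\leq1+18|t_1-t_0|\frac{h_T(1)}{|l|}\leq1+36|t_1-t_0| .
\]
This completes the proof of \eqref{eq:core2}.

Finally, \eqref{eq:Y} and $\dot\tau\geq rY$ give $\di Y/\di\tau\leq2|e|$. Since $r/y\leq2/\eps$, equation \eqref{eq:Y} also shows that $Y$ decreases whenever $Y>4|e|/\eps$. Hence
\[
Y(1)\leq Y(0)+4|e|\min\{\tau_1-\tau_0,\,1/\eps\}.
\]
Together with \eqref{eq:core1} and \eqref{eq:hN}, this proves \eqref{eq:core3}.
\end{proof}

\subsection{Set-up for the radial motion}
Fix $e$ and $l$. Then $P$ is a monotone function of $r$, so $J=\{r>r_+:P>0\}$ is an interval. On $J$ we regard $\nu$, $\xi$, and $\Psi=P/\sqrt\Delta$ as functions of $r$. Introduce the variable $\sigma$ by $\di\sigma=\Lambda\,\di r_*=\beta\Delta^{-1}\di r$.

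\begin{lemma}\label{lem:riccati}
On $J$,
\begin{equation}\label{eq:xi}
\frac{\di\log\Psi}{\di\sigma}=\xi,\qquad\frac{\di\xi}{\di\sigma}=1-\xi^2-q\,\xi,\qquad\text{where }q=\frac{3\Delta^2}{2r^2\beta^3}.
\end{equation}
In particular, $\xi$ has at most one zero in $J$, and such a zero is a non-degenerate minimum of $\Psi$. Along a null geodesic on which $r$ is not constant, each value of $r$ is taken at most twice, and $\mu$ is monotone on each of at most three intervals.
\end{lemma}

\begin{proof}
The first identity is the definition of $\nu$. Put $u=A\nu$, so that $u+y=2r\Delta e/P$. Using $\partial_rP=2re$ and \eqref{eq:basic}, we find
\[
\Delta\,\partial_ru=(u+y)\Big(\frac\Delta r+y-u\Big)-\Delta=\beta^2+\frac{\Delta}{r}u-u^2,
\qquad
\frac1r-\frac{\partial_r\beta}{\beta}=-\frac{3\Delta}{2r^2\beta^2}.
\]
Substituting $u=\beta\xi$ gives the second identity. It shows that $\di\xi/\di\sigma=1$ at every zero of $\xi$, so there is at most one zero.

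Suppose that $r$ is not constant on $\gamma$. By uniqueness for \eqref{eq:radial}, $\nu\neq0$ wherever $\mu=0$, so the zeros of $\mu$ are isolated. Between two consecutive zeros, $\Psi^2=K/(1-\mu^2)$ would exceed its common value at the two ends. Then $\Psi$ would have a local maximum in $J$, which is impossible. So $r$ has at most one turning point, and $\nu$ vanishes at most twice on $\gamma$. The last claim now follows from \eqref{eq:radial}.
\end{proof}

Consequently, on every null geodesic,
\begin{equation}\label{eq:variation}
\int_\gamma F(r)|\mu|\,\di s\leq2\int F\,\di r_*\quad\text{for all }F\geq0,\qquad\int_\gamma(1-\mu^2)|\nu|\,\di s=\int_\gamma|\di\mu|\leq6 .
\end{equation}

\subsection{The time spent near trapping}
The coefficient $q$ is not bounded uniformly in $a$. However, it is large only on a set of small $\sigma$-measure, and this is enough.

\begin{lemma}\label{lem:sublevel}
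For $0<\delta\leq\frac12$, the set $\{r\in J:|\xi|\leq\delta\}$ has $\sigma$-measure at most $100\delta$.
\end{lemma}

\begin{proof}
Let $B=\{r\in J:q>1/(2\delta)\}$. From $\Delta\leq y^2$ and $\beta^2\geq y^3/r$ we get $q\leq\frac32y^{-1/2}$, so $y<9\delta^2$ on $B$. On $B$ we also have $3\delta\Delta^2>r^2\beta^3$, and hence
\[
\frac\beta\Delta\leq\frac{\sqrt{3\delta}}{r\sqrt\beta}\leq\sqrt{3\delta}\,y^{-3/4}.
\]
The $\sigma$-measure of $B$ is therefore at most $\int_0^{9\delta^2}\sqrt{3\delta}\,y^{-3/4}\di y=12\delta$.

The set $J\setminus B$ is cut out by the inequality $9\delta^2\Delta^4\leq r(y^3+\eps^2)^3$, which has degree ten. So it is a union of at most eleven intervals. On each of them, \eqref{eq:xi} gives $\di\xi/\di\sigma\geq\frac14$ wherever $|\xi|\leq\delta$. Thus $\xi$ crosses $[-\delta,\delta]$ at most once on each interval, and it does so within $\sigma$-length $8\delta$.
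\end{proof}

\begin{lemma}\label{lem:sojourn}
For every $a\in[0,1]$, every null geodesic $\gamma$, and every $0<\delta\leq\frac12$,
\begin{equation}\label{eq:sojourn}
\int_{\gamma\cap\{\delta/2<D\leq\delta\}}\Lambda\,\di s\lesssim1,\qquad\int_{\gamma\cap\{D>1/2\}}(1-\mu^2)\Lambda\,\di s\lesssim1 .
\end{equation}
Moreover, \eqref{eq:core4} holds.
\end{lemma}

\begin{proof}
If $r$ is constant on $\gamma$, then $D=0$ and the sets in \eqref{eq:sojourn} are empty. Assume that it is not. On the first set, $|\mu|$ and $|\xi|$ are at most $\delta$, and one of them exceeds $\delta/2$. Where $|\mu|>\delta/2$, we have $\Lambda\,\di s\leq2\delta^{-1}|\di\sigma|$. By Lemmas \ref{lem:riccati} and \ref{lem:sublevel}, this part contributes at most $400$. Where $|\xi|>\delta/2$, \eqref{eq:radial} gives $\Lambda\,\di s\leq\frac83\delta^{-1}|\di\mu|$. Since $\mu$ passes through $[-\delta,\delta]$ at most three times, this part contributes at most $16$.

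On the second set, either $|\xi|>\frac12$, and then $(1-\mu^2)\Lambda\,\di s\leq2|\di\mu|$, or $|\xi|\leq\frac12<|\mu|$, and then $\Lambda\,\di s\leq2|\di\sigma|$. Apply \eqref{eq:variation} and Lemma \ref{lem:sublevel} respectively.

If $I_\omega<\infty$, then $\omega(0)=0$, and summing over dyadic $\delta$ gives
\[
\int_\gamma(1-\mu^2)\Lambda\,\omega(D)\,\di s\lesssim\sum_{j\geq0}\omega(2^{-j})\lesssim1+I_\omega .
\]
The other terms in $W$ are controlled by \eqref{eq:variation}.
\end{proof}

\subsection{The time spent near the horizon}

\begin{lemma}\label{lem:horizon}
Let $a<1$, and let $\gamma$ start on $\KS_0$ in the exterior. There is a time $\tau_\gamma\geq0$ such that
\begin{equation}\label{eq:redshift}
\int_0^{\tau_\gamma}h_N\,\di\tau\lesssim\eps^{-1}h_N(0),\qquad h_T(0)\lesssim\exp(-c\eps\tau_\gamma)\,h_N(0),
\end{equation}
where $c>0$ is universal, and such that the total $\tau$-time which $\gamma$ spends in $Z$ after $\tau_\gamma$ is $\lesssim1/\eps$.
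\end{lemma}

\begin{proof}
By Lemma \ref{lem:Z}(2), $\mu$ is non-increasing in $Z$. If $\gamma$ is in $Z$ with $\mu>\frac12$ at some time, then towards the past $r$ decreases and $\mu$ does not decrease. Such times therefore form an initial interval. Let $\tau_\gamma$ be its length, with $\tau_\gamma=0$ if it is empty; in that case \eqref{eq:redshift} is trivial. On this interval, \eqref{eq:hN}, \eqref{eq:times}, and Lemma \ref{lem:Z}(1) give
\[
h_N\simeq\frac{h_T(0)}{\Delta},\qquad\di\tau\simeq\frac{\di r}{\Delta}\leq\frac{\di\Delta}{2\eps\Delta}.
\]
Let $\Delta_0$ be the initial value of $\Delta$. Integration gives $\int_0^{\tau_\gamma}h_N\,\di\tau\lesssim h_T(0)/(\eps\Delta_0)$ and $\tau_\gamma\lesssim\eps^{-1}\log(1/\Delta_0)$. Since $h_T(0)\simeq\Delta_0h_N(0)$, these imply \eqref{eq:redshift}.

At later times in $Z$ we have $\mu\leq\frac12$, so $1+\mu\leq2(1-\mu^2)$. Using $1\leq|\mu|+(1-\mu^2)$ and Lemma \ref{lem:Z}(2), we obtain
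\[
\di\tau\simeq(\Delta+1+\mu)\,\di s\lesssim\big(\Delta|\mu|+1-\mu^2\big)\di s\lesssim|\di r|+\eps^{-1}|\di\mu| .
\]
By \eqref{eq:variation}, the integral of this over $\gamma\cap Z$ is $\lesssim1/\eps$.
\end{proof}

\subsection{The critical geodesics}

\begin{lemma}\label{lem:critical}
Let $0\leq\eps\leq\frac1{10}$. The equatorial null geodesics with $e=1$ and $l=2r_+/a$ include an ingoing and an outgoing one which traverse the region $\{z>2\eps\}$ with $|\mu|>\frac12$. On both, $h_T\simeq h_N\simeq1$ for $z\geq1$. For $2\eps\leq z\leq1$ with $z>0$,
\begin{align*}
h_T&\simeq z,&\di t&\simeq z^{-2}|\di z|&&\text{on both geodesics},\\
h_N&\simeq z^{-1},&\di\tau&\simeq z^{-2}|\di z|&&\text{on the ingoing geodesic}.
\end{align*}
\end{lemma}

\begin{proof}
Since $r_+^2+a^2=2r_+$, we have $P=z(z+2r_+)$ and $K=r_+^4/a^2$. For $z\geq2\eps$, \eqref{eq:null} becomes
\begin{equation}\label{eq:critical}
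1-\mu^2=\frac{r_+^4}{a^2(z+2r_+)^2}\cdot\frac{z+2\eps}{z}\leq\frac{r_+^2}{2a^2}<\frac34 .
\end{equation}
So the whole region is accessible and contains no turning point. In this region $\Delta\simeq z^2$, and on the ingoing geodesic $Y\simeq K/P$ by \eqref{eq:null}. The estimates now follow from \eqref{eq:flow}, \eqref{eq:hN}, and \eqref{eq:times}.
\end{proof}

\subsection{Closing the argument}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
The upper bound in \eqref{eq:energy} and the statement about $E_+$ follow from Lemma \ref{lem:energy} and \eqref{eq:liouville}.

By Lemma \ref{lem:critical}, there is a universal $C_0$ such that the critical geodesics pass between $z=z_0$ and $z=1$ within time $C_0/z_0$. Here time means $t$ for the outgoing geodesic and $\tau$ for the ingoing one. Suppose that $\eps\leq\frac1{10}$ and $t\geq2C_0$, and take $z_0=\max\{2\eps,C_0/t\}$, so that $1/z_0\simeq G(t)$. The outgoing geodesic which starts at $z_0$ has $z\geq1$ at time $t$, so $h_T$ has grown by a factor comparable to $1/z_0$. The ingoing geodesic which reaches $z_0$ at $\tau=t$ has $z\geq1$ at $\tau=0$, so $h_N$ has grown by a comparable factor. In all other cases $G(t)\lesssim1$, and we use an outgoing geodesic with $K=0$ in $r\geq8$, on which $h_T\simeq h_N\simeq e$. Concentrating $f$ on these geodesics proves the lower bound.

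Now let $a=1$. Choose solutions $f_j$ with compactly supported data, and times $t_j$, such that $E_X[f_j](0)=2^{-j}$ and $E_X[f_j](t_j)\geq j$. The substitution $f(x,v)\mapsto k^4f(x,kv)$ preserves both the Vlasov equation and $\EMS[f]$, so we may arrange that $h_X\geq j$ on the support of the $j$th datum. The sum of the data is then locally finite. It defines a smooth solution with finite initial energy and with energy at least $j$ at time $t_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morawetz}]
By \eqref{eq:times} and \eqref{eq:core4}, $\int_\gamma Wh_T\,\di t\lesssim_\omega\sup_\gamma h_T$. We can bound the supremum by either \eqref{eq:core1} or \eqref{eq:core2}, and \eqref{eq:morT} follows.

For \eqref{eq:morN}, use $1\leq|\mu|+(1-\mu^2)$ and $\Lambda\gtrsim\eps/r$ to write
\[
r^{-1-\eta}\omega(D)\lesssim r^{-1-\eta}|\mu|+\eps^{-1}(1-\mu^2)\Lambda\,\omega(D).
\]
Since $\Delta\geq z^2$, the integral of $r^{-1-\eta}\di r_*$ over $z\geq\eps/200$ is $\lesssim_\eta1/\eps$. By \eqref{eq:variation}, \eqref{eq:core4}, and $\di\tau\lesssim\di s$, the integral of $r^{-1-\eta}\omega(D)\,\di\tau$ over $\gamma\setminus Z$ is thus $\lesssim_{\omega,\eta}1/\eps$. By Lemma \ref{lem:horizon}, the same holds for the part of $\gamma\cap Z$ after $\tau_\gamma$. On both parts, $h_N\lesssim h_N(0)/\eps$ by \eqref{eq:core3}. The remaining interval $[0,\tau_\gamma]$ is covered by \eqref{eq:redshift}. Integrating against $m_f$ proves \eqref{eq:morN}.

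To see that the powers of $\eps$ are optimal, take $z_0=2\eps$ if $0<\eps\leq\frac1{10}$, and let $z_0\to0$ if $\eps=0$. The outgoing critical geodesic starting at $z_0$ has $h_T(0)\simeq z_0$. By the formula in \eqref{eq:critical}, $\mu$ changes by an amount $\gtrsim1$ on $z\geq1$, so $\int Wh_T\,\di t\gtrsim1$. The ingoing critical geodesic starting at $z=1$ has $h_N(0)\simeq1$ and $D>\frac12$, so
\[
\int r^{-1-\eta}\omega(D)h_N\,\di\tau\gtrsim_{\omega,\eta}\int_{z_0}^1z^{-3}\di z\simeq z_0^{-2}.
\]

Finally, let $I_\omega=\infty$ and fix $a\in[0,1]$. For $e=1$ and $l=0$, the function $\Psi=A/\sqrt\Delta$ tends to infinity at both ends of $(r_+,\infty)$. By Lemma \ref{lem:riccati}, it has a unique, non-degenerate minimum $r_c$. Since $\Psi(r_c)^2\geq a^2$, there is an ingoing null geodesic with $K=\Psi(r_c)^2$ which starts at the equator at some $r>r_c$. It approaches $r_c$, and, with constants that may depend on $a$,
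\[
|\mu|\simeq D\simeq r-r_c,\qquad h_T\simeq h_N\simeq1,\qquad\di t\simeq\di\tau\simeq\frac{|\di r|}{r-r_c}.
\]
Along it, the integrals corresponding to \eqref{eq:morT} and \eqref{eq:morN} both diverge, because $I_\omega=\infty$. Concentrating $f$ on this geodesic over longer and longer time intervals shows that neither estimate holds with any constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wave}]
We use the following theorem of Sbierski \cite{Sb} (Section 2.4 of the arXiv version). Consider a globally hyperbolic spacetime with a time function whose zero set is a Cauchy surface, a future-directed timelike vector field $X$, and a null geodesic $\gamma$ meeting the slices at times $0$ and $t$. Assume that the lapse, $g(X,n)$, $1/g(X,X)$, and the components of $\nabla X$ in an orthonormal frame containing $n$ are bounded, up to time $t$, in the causal future of a neighbourhood of $\gamma(0)$. Then, for every $\delta>0$, there is a smooth solution of $\Box_g\psi=0$ whose $X$-energy equals $h_X(\gamma(0))$ at time $0$ and is at least $h_X(\gamma(t))-\delta$ at time $t$.

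For $X=T$, we apply this in the exterior, where the causal future in question is relatively compact. For $X=N$, we apply it in the domain of dependence of $\KS_0\cap\{r>r_+\}$. There the causal future in question is relatively compact in $\{r\geq r_+\}$, on which $N$ and $\tau$ are regular. The geodesics in the proof of Theorem \ref{thm:energy} now give the result.
\end{proof}

\begin{remark}\label{rem:ABJ}
With $F=(e^2+K)^2$, the model energy of \cite{ABJ} is comparable to $E_T[(1+e^2/h_T^2)Ff]$. Since $e$ and $F$ are conserved and \eqref{eq:core2} is symmetric in the two points, that energy is uniformly bounded for every $a<1$. The ingoing critical geodesic shows that it is not when $a=1$. The cut-off bulk term of \cite{ABJ} is bounded by a multiple of $\int E_T[W_0Ff]\,\di t$, where
\[
W_0=\frac{\Delta}{A^2}\mu^2+\frac{\mathbf{1}_{r\not\simeq3}}{r}\Big(1-\mu^2+\frac{\Delta}{r^4}\Big).
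\]
By \eqref{eq:el}, $A\nu=r-3+O(a)$. So, for small $a$, we have $W_0\lesssim W$ with $w=\Delta/A^2$, and \eqref{eq:morT} contains the cut-off estimate of \cite{ABJ}.
\end{remark}

\section{The pointwise estimates}\label{sec:pointwise}

In this section, constants may depend on $a$ and $R$ unless they are called universal.

\subsection{Decay in the subextremal case}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}(1)]
By \eqref{eq:core3}, $h_N\lesssim1$ on the support of $f$. It therefore suffices to bound the measure of $\{v\in\cone_x:f(x,v)\neq0\}$, for $x\in\KS_\tau$ with $r\leq R$ and $\tau$ large. By continuity, we may assume that $x$ lies off the axis and off the horizon. Take $v$ in this set, and let $\gamma$ be the geodesic segment from $\KS_0$ to $(x,v)$. Then $|e|+K\lesssim1$, and $|l|\lesssim\sin\theta$ at $x$.

\emph{Step 1: two ways of staying for a long time.} By \eqref{eq:el}, $\xi=1+O(1/r)$ as $r\to\infty$. So there is a universal $R_1$ such that $\xi>\frac12$ for $r\geq R_1$. By \eqref{eq:radial}, $r$ has no local maximum there, and $\gamma$ lies in $r\leq\max\{R,R_1\}$. The time which $\gamma$ spends outside $Z$ with $D>\frac12$ is $O(1)$, by \eqref{eq:variation} and \eqref{eq:sojourn}.

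The set $\{D\leq\frac12\}$ lies outside $Z$ and in $r\leq R_1$, where $\Lambda$ is at least a universal multiple of $\eps$. Adding up the dyadic pieces in \eqref{eq:sojourn} and using Lemma \ref{lem:horizon}, we find
\[
\tau\leq\tau_\gamma+O(1)+C_1\eps^{-1}\log\big(1/\min\nolimits_\gamma D\big),
\]
with $C_1$ universal. Put $\delta=C\exp(-c\eps\tau)$, where $c$ is small and universal and $C$ is large. If $\tau_\gamma\geq\tau/2$, then $h_T\leq\delta$ at $x$, by \eqref{eq:redshift} and \eqref{eq:core2}. By Lemma \ref{lem:strip}, such $v$ form a set of measure $O(\delta)$. For all other $v$, we have $\min_\gamma D\leq\delta$.

\emph{Step 2: the constants of motion are almost those of a trapped orbit.} Suppose that $D\leq\delta$ at a point of $\gamma$ of radius $r_0$. Then $r_0\in[r_++\eps/200,R_1]$, and $q$ is bounded near this interval. Since $\delta$ is small, \eqref{eq:xi} gives $\di\xi/\di\sigma\geq\frac12$ as long as $|\xi|\leq\delta$. Move from $r_0$ in the direction in which $|\xi|$ decreases. Because $\di\log\Psi/\di\sigma=\xi$, we stay in $J$, and we reach a zero $r_c$ of $\xi$ within $\sigma$-distance $2\delta$. Moreover $\Psi(r_0)/\Psi(r_c)=1+O(\delta^2)$. Since $K=(1-\mu^2)\Psi^2$, it follows that
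\begin{equation}\label{eq:Kc}
|K-\Psi(r_c)^2|\lesssim\delta^2 .
\end{equation}
By Lemma \ref{lem:riccati}, $\Psi(r_c)$ depends only on $e$ and $l$.

\emph{Step 3: the measure of the set \eqref{eq:Kc}.} On each of the two halves $\pm\mu>0$ of $\cone_x$,
\[
\di v=\frac{\di e\,\di l\,\di v_\theta}{|\mu P|\sin\theta}.
\]
For fixed $e$ and $l$, the difference $K-v_\theta^2$ is constant on $\cone_x$, so \eqref{eq:Kc} confines $v_\theta$ to a set of length $O(\delta)$. Since $|e|\lesssim1$ and $|l|\lesssim\sin\theta$, the part of the set with $|\mu P|\geq\sqrt\delta$ has measure $O(\sqrt\delta)$. So does the part with $|\mu P|\leq\sqrt\delta$, by Lemma \ref{lem:strip} with $\alpha=\rho^2\di r$. Hence $\EMS[f](N,N)\lesssim\sqrt\delta\,\|f\|_{L^\infty}$.
\end{proof}

\subsection{Growth in the extremal case}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}(2)]
Constants may now depend on $f$. Let $p=2e-l$, so that $P=p+ez(z+2)$ and $\Delta=z^2$. A geodesic which crosses the horizon does so with $\rho^2v^r=-p<0$, and there $Y=K/(2p)$ by \eqref{eq:ham}. The flux measure on the horizon is $f|v^r|\,\di v$ times $\rho^2\di\tau$ times the standard measure on $S^2$. Liouville's theorem and \eqref{eq:hN} therefore give
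\begin{equation}\label{eq:H}
H(\tau):=\int_0^\tau\!\!\int_{S^2}\EMS[f](N,N)\big|_{r=1}\simeq\int_{\Gamma_\tau}\Big(p+\frac Kp\Big)^2\frac{\di m_f}{p},
\end{equation}
where $\Gamma_\tau$ is the set of geodesics that cross the horizon by time $\tau$.

\emph{Upper bound.} The quantities $p$ and $K$ cannot both vanish. If they did, then $b=0$, so $p=e(2-\sin^2\theta)$; this would give $e=0$ and $P=0$. By compactness, $|p|+K\simeq1$ on the support of the data. On $\Gamma_\tau$, estimate \eqref{eq:core3} gives $K/p\lesssim1+\tau$, and hence $p\gtrsim1/(1+\tau)$. The integrand in \eqref{eq:H} is $\lesssim p^{-3}$, and $m_f\{|p|\leq\delta\}\lesssim\delta$ by Lemma \ref{lem:strip}. A dyadic sum in $p$ gives $H(\tau)\lesssim(1+\tau)^2$.

\emph{Lower bounds.} At the point in the hypothesis, $p=0$, so $e>0$ and $K>0$. Choose a neighbourhood $U$ of it, within the data, on which $f$, $e$, $K$, $z$, and $4e^2-K$ are all comparable to $1$ and $v^r<0$. As $v^r\neq0$ and $l\neq0$, the functions $(p,e,v_\theta)$ are local coordinates on the fibres. So, for small $\delta$,
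\begin{equation}\label{eq:mass}
m_f\big(U\cap\{\delta\leq p\leq2\delta\}\big)\gtrsim\delta .
\end{equation}
Consider a geodesic from $U$ with $p>0$ small. Then $P\geq2ez$, so $1-\mu^2\leq K/(4e^2)$, and $\mu$ stays negative and bounded away from zero. By \eqref{eq:null}, \eqref{eq:flow}, and \eqref{eq:hN},
\[
P\simeq p+z,\qquad h_N\simeq Y\simeq\frac1{p+z},\qquad\di\tau\simeq\frac{|\di z|}{(p+z)^2}.
\]
Hence the geodesic crosses the horizon at a time comparable to $1/p$.

Take $\delta=C/\tau$ in \eqref{eq:mass}, with $C$ large. These geodesics belong to $\Gamma_\tau$, so \eqref{eq:H} gives $H(\tau)\gtrsim\delta^{-2}\simeq\tau^2$. Next take $\delta=c/\tau$, with $c$ small. These geodesics are still in the exterior at time $\tau$, and integrating $\di\tau$ shows that $p+z\lesssim1/\tau$ at that time. They therefore lie in $z\lesssim1/\tau$ and have $h_N\gtrsim\tau$. By \eqref{eq:liouville} and \eqref{eq:mass}, their total energy is $\gtrsim1$.
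\end{proof}

\end{document}
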